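\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[subsection]
\renewcommand{\thelemma}{\arabic{lemma}}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand\dem{\noindent{\it Proof.}\ }
\newcommand\findem{\hfill$\square$\medskip}

\newcommand\FF{{\mathbb F}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\bbA{{\mathbb A}}
\newcommand\bA{\breve{\mathbb A}}
\newcommand\Ql{\overline{\mathbb Q}_\ell}
\newcommand\calA{{\mathcal A}}
\newcommand\calE{{\mathcal E}}
\newcommand\calF{{\mathcal F}}
\newcommand\calG{{\mathcal G}}
\newcommand\calH{{\mathcal H}}
\newcommand\calL{{\mathcal L}}
\newcommand\calO{{\mathcal O}}
\newcommand\frakC{{\mathfrak C}}
\newcommand\sB{{\mathsf B}}
\newcommand\sM{{\mathsf M}}
\newcommand\sQ{{\mathsf Q}}
\newcommand\sU{{\mathsf U}}
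\newcommand\Tr{{\rm Tr}}
\newcommand\Gal{{\rm Gal}}
\newcommand\Frob{{\rm Frob}}
\newcommand\GL{{\rm GL}}
\newcommand\Iw{{\rm Iw}}

\begin{document}

\title{Shtukas with symmetric modifications and the base change
identity for all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $F$ be the function field of a curve over $\FF_q$ and let $G$ be a
connected reductive group over $F$. Fix a level and a representation $V$
of degree zero of the dual group. Write $B_r$ for the compactly supported
intersection cohomology of the stack of $G$-shtukas with $r$
modifications, all of type $V$. It carries actions of the Hecke operators
$f$, of the $r$-tuples $(g_1,\ldots,g_r)$ of Galois elements of equal
degree, and of the cyclic permutation $\tau$. The main theorem of Ng\^o's
paper \cite[3.3]{N} is the base change identity
$$\Tr(f\,g_1\cdots g_r,\,B_1)=\Tr(f\,(g_1,\ldots,g_r)\tau,\,B_r).\eqno(*)$$
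It is proved there for the multiplicative group of a division algebra of
dimension $d^2$ with at least $d^2r\|\lambda\|$ totally ramified places,
$\lambda$ being the highest weight of $V$. This hypothesis makes the
stacks proper. Ng\^o deduced from $(*)$ a fundamental lemma for base
change. He suggested that other groups admit a similar comparison, and
named two obstacles: counting $G$-shtukas and compactifying their moduli.

The local consequence has since been extended by Feng \cite{Fe}, and to
all unramified groups by Bartling and Ito \cite{BI} and by Jiang
\cite{Ji}. Less is known globally. Lau studied the properness and the
virtual cohomology of these stacks for division algebras \cite{La1,La2}.
Ng\^o and Ng\^o Dac counted the regular elliptic $G$-shtukas \cite{NN},
and Hamacher and Kim counted points on Igusa varieties \cite{HK}. Xue
proved that the cohomology sheaves are always unions of local systems
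\cite{X2}. V.~Lafforgue and Zhu described the part of the cohomology
lying over elliptic parameters \cite{LZ}, and on that part both sides of
$(*)$ can be read off from their result.

In this paper we treat every connected reductive group, in every
characteristic and at every level. We attach to the root datum an integer
$e(G)$. It equals $1$ for the inner forms of $\GL_d$, $d$ for
${\rm SL}_d$, $2$ for ${\rm Sp}_{2d}$ and $60$ for $E_8$. We prove that
{\em the right side of $(*)$, as a function of $f$ and of
$g_1\cdots g_r$, depends only on $r$ modulo $e(G)$}. Thus $(*)$ holds for
$r\equiv1$. For $r\equiv0$ we find a second identity, in which the left
side is replaced by a trace on automorphic forms. The only assumption is
that $f$ acts with finite rank, so that the traces are defined. This holds
for all $f$ in the case of a division algebra. For any $G$, it holds as
soon as $f$ is supercuspidal at one place. Nothing is assumed about the
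parameters.

We also prove a converse for split groups whose centre has a character
group with cyclic torsion. These include the split groups whose centre is
a torus, and the split almost simple groups other than ${\rm Spin}_{4m}$.
For them we find exactly the pairs $(r,r')$ that give the same traces,
and $e(G)$ is the least period. We do not prove the converse for other
groups, and we do not define regularized traces for operators of infinite
rank.

As in \cite{N}, we count fixed points above cyclic points and apply
Chebotarev's theorem. The main new step is a fixed point formula for
operators of finite rank. Hecke correspondences do not preserve the open
substacks of finite type. We add components to them, away from the
diagonal, until Varshavsky's form \cite{V2} of Fujiwara's theorem applies.
This requires the properness of horospheres and an injectivity theorem for
truncations. For split groups these are due to Varshavsky \cite{V1} and
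Xue \cite{X1}, and we prove the versions we need. The count is then
reduced to regular elliptic terms by functions at an auxiliary place, in
the spirit of Labesse's elementary functions \cite{Lab}.

Chapter 1 deals with horospheres and Chapter 2 with the cohomology of
truncations. The theorems are stated in 3.2 and explained heuristically in
3.3. Chapter 4 contains the fixed point formula and the count. The proofs
are completed in Chapter 5.

\section*{Notation}

Let $X$ be the smooth projective geometrically connected curve with
function field $F$, and $\bbA$ the ring of ad\`eles. Let $k$ be an
algebraic closure of $\FF_q$ and $\sigma$ the Frobenius. Put
$L=F\otimes_{\FF_q}k$ and let $\bA$ be the ring of ad\`eles of $L$. We fix
$\ell\nmid q$ and an isomorphism $\Ql\simeq\mathbb C$. Traces on graded
spaces are alternating sums.

Let $\Lambda$ be the cocharacter lattice in the based root datum of $G$,
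$W$ the Weyl group, and $\Gamma$ the finite group through which the Galois
group acts on the datum. Put ${}^LG=\hat G\rtimes\Gamma$. Let $\calG$ be a
parahoric model of $G$ over $X$. The level $N$ is a non-empty finite
subscheme outside which $\calG$ is reductive. We put $X'=X-N$ and write
$K=\prod K_v$ for the congruence subgroup of level $N$, with volume $1$.
Fix an id\`ele of non-zero degree supported on $N$, and let $\Xi$ be the
group of its images under the $F$-rational central cocharacters.

A Hecke operator is a compactly supported $K$-bi-invariant function on
$G(\bbA)$. After enlarging $N$, which changes no trace, we always assume
that it is the unit outside $N$.

Let $\Delta$ be the set of $\Gamma$-orbits of simple roots. A parabolic
subgroup has {\em type} $J\subset\Delta$ if the simple roots of its Levi
quotient are those outside $J$. For $j\in\Delta$, let $2\rho_j$ be the sum
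of the roots of the unipotent radical in type $j$. Let $\mathfrak a$ be
the space of $\Gamma$-invariant real coweights of $G^{\rm ad}$, with
coordinates $\mu_j=\langle2\rho_j,\mu\rangle$ and corresponding basis
$(\epsilon_j)$. The roots in $j$ define one linear form $\alpha_j$ on
$\mathfrak a$. We have $\alpha_j(\epsilon_j)>0$ and
$\alpha_i(\epsilon_j)\le0$ for $i\ne j$, and the principal submatrices of
$(\alpha_i(\epsilon_j))$ have inverses with non-negative entries. The
letter $t$ denotes a point of $\mathfrak a$ with integral coordinates. It
is {\em $C$-regular} if $\alpha_j(t)\ge C$ for all $j$, and
{\em sufficiently regular} if this holds for a large enough $C$.

\section{Shtukas and their horospheres}

\subsection{Shtukas with several modifications}

Fix a non-empty finite family $(V_i)_{i\in I}$ of irreducible
representations of ${}^LG$. We assume that it has {\em degree zero}: the
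identity component of $Z(\hat G)^\Gamma$ acts trivially on
$\bigotimes V_i$. In \cite{N} the set $I$ has one element. Put
$I_r=I\times\ZZ/r$ for $r\ge1$, and $I_0=\emptyset$.

A shtuka is a $\calG$-torsor $\calE$ on $X$ together with legs
$u_{i,a}\in X'$ indexed by $I_r$, an isomorphism
$\phi:{}^\sigma\calE\to\calE$ outside the legs which is bounded by $V_i$
at $u_{i,a}$, and a $\phi$-invariant trivialization on $N$. We divide
the stack of shtukas by $\Xi$, and we work where the legs are pairwise
distinct. The result is a separated Deligne--Mumford stack, locally of
finite type. Bounding the slopes of the vector bundle attached to a
suitable faithful representation of $G^{\rm ad}$ defines open substacks of
finite type. They are quotients of quasi-projective schemes by finite
groups. See \cite{V1} and \cite[\S12]{VL}.

Let $\calF$ be the tensor product of the Satake sheaves of the legs. We
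shift each factor by $0$ or $1$ so that it lives in even degrees. At a
place $x$, the trace function of the factor attached to $V_i$ is then the
spherical function $h_{V_i,x}$ whose Satake transform is the character of
$V_i$. It is evaluated at $\xi^{-1}\phi({}^\sigma\xi)$, for a local
trivialization $\xi$. All cohomology has coefficients in $\calF$ or in its
inverse images.

For the rest of this chapter, $Y$ is the fibre of the stack at a system of
legs with values in an algebraically closed field $\Omega$. The constants
written $O(1)$ depend neither on $\Omega$ nor on the legs.

\subsection{Stable parabolic subgroups}

A {\em stable parabolic} of $\calE\in Y(\Omega)$ is a $\phi$-stable
parabolic subgroup of the generic fibre of ${\rm Aut}(\calE)$. Two
parabolics are {\em adjacent} if they contain a common Borel subgroup over
some extension. For each $j$, embed the variety of parabolics of type $j$
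anticanonically in the projective space of a representation of
$G^{\rm ad}$, and extend this to a representation of $\calG$ on a vector
bundle. Let $\calE_j$ be the associated bundle. A stable parabolic $P$ of
type $j$ defines a line subbundle of $\calE_j$, whose degree we call
$\deg P$. Let $d_j(\calE)\in\ZZ\cup\{-\infty\}$ be the largest of these
degrees.

\begin{lemma}
There is a constant $c_0$, independent of $\Omega$ and of the legs, with
the following property. Let $Q$ be a stable parabolic of type $J$,
possibly the whole group. There are $\mu\in\mathfrak a$ and a Borel
subgroup $\sB\subset Q$, defined over a finite extension, such that the
following holds, $\sB_j$ being the parabolic of type $j$ containing $\sB$.
\begin{enumerate}
\item[(a)] $\alpha_j(\mu)\ge-c_0$ for $j\notin J$.
\item[(b)] If $j\in J$ or $\alpha_j(\mu)\ge c_0$, then $\sB_j$ is stable
and $|\deg\sB_j-\mu_j|\le c_0$.
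\item[(c)] A stable $P$ of type $j$ adjacent to $Q$ satisfies
$\deg P\le\mu_j+c_0$, and $\deg P\le\mu_j-\alpha_j(\mu)+c_0$ unless
$P=\sB_j$. If $\alpha_i(\mu)\ge0$ for all $i\in J$, this holds without
the adjacency condition.
\end{enumerate}
\end{lemma}

\dem We follow Harder's reduction theory \cite{Ha}. Let $F_1/F$ be a
finite Galois extension splitting $G$, and let $X_1$ be a connected
component of the base change to $\Omega$ of its curve. Outside a fixed
finite set, $\calE$ induces on $X_1$ a torsor under the split adjoint
group. Extend it to a torsor $\calE'$ on $X_1$ by means of formal
trivializations of $\calE$. A Borel subgroup $\sB$ of the generic fibre
has a degree, which is a coweight. Let $m(\sB)$ be this degree divided by
the degree of $X_1$ over $X_\Omega$. Let $\alpha$ be a simple root and
$\varpi_\alpha$ its fundamental weight. The number
$\langle\varpi_\alpha,m(\sB)\rangle$ depends only on the corresponding
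maximal parabolic $P_\alpha\supset\sB$, and we call it $\deg'P_\alpha$. If
$P\supset\sB$ is stable of type $j$, then
$\deg P=\langle2\rho_j,m(\sB)\rangle+O(1)$.

Choose $\sB\subset Q$ maximizing $\sum_\alpha\deg'P_\alpha$, and put
$m=m(\sB)$. A vector bundle of rank two has a line subbundle of at least
half its degree, up to $O(1)$. Hence $\langle\beta,m\rangle\ge-O(1)$ for
the simple roots $\beta$ outside $J$. If $P_\alpha$ has relative position
$w$ to $\sB$, its line in a highest weight representation maps
non-trivially to the graded piece of extremal weight given by $w$. Thus
$\deg'P_\alpha\le\langle w\varpi_\alpha,m\rangle$. If $P_\alpha$ is
adjacent to $Q$, then $\varpi_\alpha-w\varpi_\alpha$ is a sum of simple
roots outside $J$, and $\alpha$ occurs in it unless $P_\alpha\supset\sB$.
This gives (a), and the inequalities of (c) for $m$ and for each simple
root separately. If all $\langle\beta,m\rangle$ are at least $-O(1)$,
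adjacency is not needed.

In particular $\langle\varpi_\alpha,m\rangle$ is, up to $O(1)$, the
maximum of $\deg'P_\alpha$ over the $P_\alpha$ adjacent to $Q$. Consider
the pairs $(\theta,a)$, with $\theta\in\Gal(F_1/F)$ and
$0\le a\le[F_1:F]$, such that $\theta\otimes\sigma^a$ preserves $X_1$.
Every $\theta$ and every $a$ occurs. Together with $\phi^a$, such a pair
gives a semilinear automorphism of the generic fibre. It fixes $Q$, acts
on types through $\theta$, and changes $\calE'$ by a bounded modification.
So it changes $\deg'$ by $O(1)$, and $\theta m=m+O(1)$. Let $\mu$ be the
average of $m$ under $\Gamma$. If $\alpha_j(\mu)$ is large, the
inequalities show that all these automorphisms fix $\sB_j$. Then $\sB_j$
descends to $\Omega(X)$ and is stable. \findem

\subsection{Truncations}

The {\em horosphere} $Y_J^t$ classifies shtukas equipped with
$\phi$-stable line subbundles $\calL_j\subset\calE_j$ of degree $t_j$, for
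$j\in J$, which generically define a parabolic $Q$ of type $J$. It depends
only on $(t_j)_{j\in J}$, and $Y_\emptyset^t=Y$. If we allow invertible
subsheaves instead of subbundles, we obtain a stack which is projective
over $Y$. It follows that the condition
\begin{center}
$\deg P\le t_j$ for all $j$ and all stable $P$ of type $j$ adjacent to $Q$
\end{center}
defines an open substack $Y_J^{\le t}$ of $Y_J^t$. Put
$H_J(t)=H^*_c(Y_J^{\le t})$. We omit $J$ when it is empty. The substack
$Y^{\le t}=\{d_j\le t_j\mbox{ for all }j\}$ remains open when the legs vary.

\begin{proposition}
\begin{enumerate}
\item[(a)] $Y_J^{\le t}$ is of finite type.
\item[(b)] Fix $c$, and let $t$ be sufficiently regular. At a point
$(\calE,Q)$ of $Y_J^{\le t}$, one Borel subgroup of $Q$ is contained, for
all $j$, in every stable parabolic of type $j$ and degree at least $t_j-c$.
\item[(c)] Let $t$ be sufficiently regular and $j\notin J$. Then
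$Y_{J\cup j}^{\le t}$ is the inverse image of $Y_J^{\le t}$ in
$Y_{J\cup j}^t$, and it maps properly and bijectively onto
$Y_J^{\le t}-Y_J^{\le t-\epsilon_j}$.
\end{enumerate}
\end{proposition}

\dem Take $\mu$ and $\sB$ as in Lemma 1 of 1.2 and put $\delta=\mu-t$.
Suppose that $t$ is $0$-regular. For each $j$, part (b) of the lemma gives
$\delta_j\le c_0$ or $\alpha_j(\delta)\le c_0$. The sign properties of
$(\alpha_i(\epsilon_j))$ then give $\delta_j\le O(1)$ for all $j$. For
arbitrary $t$ we get the same with a constant depending on $t$. Parts (a)
and (b) of the lemma also bound $\mu$ from below. So the slopes of the
associated vector bundles are bounded, which proves (a).

Since $\delta$ is bounded above, a lower bound on $\delta_j$ gives a lower
bound on $\alpha_j(\delta)$, and then $\alpha_j(\mu)$ is large. This
applies to $j\in J$, so part (c) of the lemma holds for all stable $P$. If
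$\deg P\ge t_j-c$, it gives $\delta_j\ge-c-c_0$. Hence $\alpha_j(\mu)$ is
large and $P=\sB_j$. This proves (b).

The first assertion of (c) and the bijectivity follow from (b). Over
$Y_J^{\le t}$, an invertible subsheaf of degree $t_j$ defining a stable
parabolic adjacent to $Q$ is necessarily saturated. This gives properness.
\findem

For sufficiently regular $t$ and $j\notin J$, we thus have an exact
sequence
\begin{equation}\label{les}
\cdots\to H_J(t-\epsilon_j)\to H_J(t)\to H_{J\cup j}(t)\to\cdots
\end{equation}

\begin{lemma}
Fix $C$ and $J$. For $j\in J$, fix an integral vector $\omega_j$ with
$\alpha_j(\omega_j)>0$ and $\alpha_i(\omega_j)=0$ for $i\ne j$. From any
$C$-regular $t$, by subtracting vectors $\epsilon_j$ with $j\notin J$ one
at a time and staying $C$-regular, one reaches a point
$$t^0=t^1+\sum_{j\in J}n_j\omega_j,\qquad n_j\in\mathbb N,$$
with $t^1$ in a fixed finite set. If $t$ is sufficiently regular, the
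$n_j$ for $j\in J$ and the $t_j-t^0_j$ for $j\notin J$ are as large as we
like.
\end{lemma}

\dem Subtracting $\epsilon_j$ decreases only $\alpha_j$. The process stops,
since the regular points are bounded below, and at the end
$C\le\alpha_j(t^0)<C+\alpha_j(\epsilon_j)$ for $j\notin J$. For the last
assertion, use $\alpha_j(t^0)\ge\alpha_j(t)$ for $j\in J$ and
$\alpha_j(t-t^0)\le\alpha_j(\epsilon_j)(t_j-t^0_j)$ for $j\notin J$.
\findem

\subsection{On the properness of horospheres}

The legs are {\em generic} if they lie over the generic point of $X^{I_r}$.

\begin{proposition}
For generic legs, $Y_J^t\to Y$ is proper.
\end{proposition}

\dem We check the valuative criterion for a complete discrete valuation
ring $R$ over $\Omega$ with algebraically closed residue field. On the
regular surface $X_R$, the saturation of $\calL_j$ is invertible, and its
inclusion in $\calE_j$ vanishes on a finite subscheme $D$ of the special
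fibre. We must show that $D$ is empty. By stability, ${}^\sigma D=D$
outside the legs.

Let $x\in D$. If the Frobenius orbit of $x$ is infinite, it contains at
least two points of the symmetric difference of $D$ and ${}^\sigma D$.
Both are legs, which is impossible for generic legs. If the orbit is
finite, of length $m$, it contains no leg. The intersection of $D$ with
the constant section through $x$ has finite non-zero length. Pull-back by
$\sigma^m$ preserves this intersection and multiplies its length by $q^m$,
which is again impossible. \findem

\begin{corollary}
Fix $c$. For generic legs, $t$ sufficiently regular and $m\ge t_j-c$, the
locus $d_j=m$ is closed in $Y^{\le t}$.
\end{corollary}

\dem By Proposition 1(b) of 1.3, it is the intersection of $Y^{\le t}$
with the image of the horosphere of type $j$ and degree $m$. \findem

\subsection{Level structures and translations}

Let $v$ be a place lying under no leg. The group $G(F_v)$ acts on the
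right on the cover of $Y$ which classifies $\phi$-invariant formal
trivializations $\xi_v$ extending the level structure. If $Q$ is a stable
parabolic, then $\xi_v^{-1}Q\xi_v$ is defined over $F_v$. Given an
$F_v$-parabolic $\sQ=\sM\sU$ of type $J$, let $\tilde Y_\sQ^{\le t}$ be
the locus $\xi_v^{-1}Q\xi_v=\sQ$ in the induced cover of $Y_J^{\le t}$.
Let $\Sigma_\sQ(t)$ be its compactly supported cohomology, defined as a
limit over finite levels. We identify these groups with their
$F_v$-points and put $K_\sQ=K_v\cap\sQ$. Then
$$H_J(t)=\bigoplus_\sQ\Sigma_\sQ(t)^{K_\sQ},$$
the sum being over the finitely many $K_v$-conjugacy classes.

Every parabolic adjacent to $\sQ$ contains $\sU$ and the centre of $\sM$.
If it has type $j$, it acts on its line through $2\rho_j$. It follows
first that $\sU$ preserves $\tilde Y_\sQ^{\le t}$, so that
$\Sigma_\sQ(t)$ is a smooth representation of $K_\sQ\sU$. Next, for
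$j\in J$, take an $F_v$-rational central cocharacter of $\sM$ which is a
positive multiple of the sum of the fundamental coweights in $j$. Let
$a_j$ be its value at the inverse of a uniformizer. Translation by $a_j$
adds a fixed vector $\omega_j$, as in Lemma 2 of 1.3, to the degrees of
all the parabolics adjacent to $Q$. For $a=\prod a_j^{n_j}$ and
$\omega=\sum n_j\omega_j$ we obtain
\begin{equation}\label{shift}
\Sigma_\sQ(t+\omega)^{K_\sQ}=\Sigma_\sQ(t)^{aK_\sQ a^{-1}},
\end{equation}
compatibly with increasing the $t_j$, $j\notin J$. For $n_j\ge0$,
conjugation by $a$ expands $\sU$.

\section{The cohomology of truncations}

\subsection{Local systems and excursion operators}

Let $B_r$ be the direct sum of the compactly supported direct images of
$\calF$ on the space of legs, or a geometric fibre of this sheaf. It is the
limit of the $H(t)$. Let $\Pi_I\subset\pi_1(X')^I$ be the subgroup of
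families whose members have the same degree in $\hat\ZZ$. This is the
image of $\pi_1(X'^I)$. We use three known results.

\begin{enumerate}
\item[(A)] The sheaf $B_r$ extends to a union of local systems on
$X'^{I_r}$, and its fibre carries an action of ${\rm Weil}(X')^{I_r}$
which commutes with the Hecke operators \cite{X2}. In particular
$\pi_1(X'^{I_r})$ acts through $\Pi_{I_r}$.
\item[(B)] Consequently the excursion operators of \cite[\S\S10--12]{VL}
act on $B_r$. They include operators $S_{V,g}$ with
$S_{V,\Frob_x}=h_{V,x}$. On a finite-dimensional stable subspace, every
system of eigenvalues comes from a continuous semisimple parameter
$\psi:{\rm Weil}(X')\to{}^LG(\Ql)$, and $S_{V,g}$ has eigenvalue
$\Tr(\psi(g),V)$.
\item[(C)] The space $B_0$ consists of the finitely supported automorphic
functions. A finite-dimensional subspace stable under the unramified Hecke
operators consists of cusp forms. The cusp forms are a finite direct sum
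of finite-dimensional generalized eigenspaces $\mathfrak H_\psi$, whose
parameters extend to $\pi_1(X')$ \cite[\S\S8, 11, 12]{VL}.
\end{enumerate}

\subsection{Injectivity}

\begin{proposition}
For generic legs and $t$ sufficiently regular, the map
$H_J(t)\to H_c^*(Y_J^t)$ is injective for every $J$. In particular $H(t)$
is a subspace of $B_r$, and $H(t)\to H_J(t)$ is surjective.
\end{proposition}

\dem Let $\ker_J(t)$ be the kernel. It vanishes for $J=\Delta$, and we use
descending induction on $J$. Choose $C$ so that, for $C$-regular $t$ and
all $j\notin J$, the sequence (\ref{les}) is exact and
$\ker_{J\cup j}(t)=0$. By 1.4 the map $Y^t_{J\cup j}\to Y_J^t$ is proper.
So restriction sends $\ker_J(t)$ into $\ker_{J\cup j}(t)=0$, and
$\ker_J(t-\epsilon_j)\to\ker_J(t)$ is onto. With the notation of Lemma 2
of 1.3, $\ker_J(t^0)\to\ker_J(t)$ is therefore onto.

We take the $\omega_j$ from a place $v\in X'$ at which $G$ splits, with
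$\sQ$ and $\sM$ standard. Then $aK_\sQ a^{-1}\supset K_\sQ$, and
(\ref{shift}) gives compatible injections
$$H_J(t^0+m\epsilon)\hookrightarrow H_J(t^1+m\epsilon),\qquad
\epsilon=\sum_{j\notin J}\epsilon_j,\quad m\ge0.$$
There are finitely many $t^1$, and each $\ker_J(t^1)$ is
finite-dimensional. So there is one $m$ such that each of them dies in
$H_J(t^1+m\epsilon)$. Then $\ker_J(t^0)$ dies in $H_J(t^0+m\epsilon)$. For
$t$ sufficiently regular we have $t\ge t^0+m\epsilon$, and hence
$\ker_J(t)=0$.

It follows that the sequences (\ref{les}) break into short exact
sequences, which gives the last assertion. \findem

\subsection{Hecke operators of finite rank}

If $G$ is the multiplicative group of a division algebra, there is no
proper type in which all the groups $G_{F_v}$ have a parabolic subgroup.
By 1.5 there are then no proper stable parabolics for generic legs. So $Y$
is of finite type and every Hecke operator has finite rank.

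In general, call $f=f_v\otimes f^v$ {\em supercuspidal at $v\in N$} if
$\int_\sU f_v(gug')\,du=0$ for all $g,g'\in G(F_v)$ and all proper
parabolics $\sQ=\sM\sU$. The next lemma adapts an argument of Boyer
\cite{Bo}.

\begin{lemma}
Fix any system of legs, and $v\in N$. For $t$ sufficiently regular, the
vectors of $\Sigma_\sQ(t)^{K_\sQ}$ are fixed by $\sU$.
\end{lemma}

\dem For a smooth representation $\Sigma$ of $K_\sQ\sU$, let $\Sigma'$ be
the kernel of the map from $\Sigma^{K_\sQ}$ to the $\sU$-coinvariants of
$\Sigma$. This functor is exact, and $\Sigma'=0$ if and only if $\sU$
fixes $\Sigma^{K_\sQ}$.

We use descending induction on the type $J$ of $\sQ$. Let $j\notin J$. By
Proposition 1(c) of 1.3, the complement of
$\tilde Y_\sQ^{\le t-\epsilon_j}$ in $\tilde Y_\sQ^{\le t}$ lies over the
profinite set of parabolics $\sQ_1\subset\sQ$ of type $J\cup j$, and its
fibres have cohomology $\Sigma_{\sQ_1}(t)$. The group $\sU$ lies in the
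unipotent radical of each $\sQ_1$. By induction, the functor kills the
cohomology of this complement. Hence $\Sigma_\sQ(t)'=\Sigma_\sQ(t^0)'$.

Now apply (\ref{shift}) to $t^0=t^1+\omega$. When the $n_j$ are large,
$aK_\sQ a^{-1}$ contains $K_v\cap\sM$ and any given compact open subgroup
$\sU_1$ of $\sU$. The vectors of $\Sigma_\sQ(t^1)$ fixed by these two
groups form a finite-dimensional space, which decreases as $\sU_1$ grows.
For $\sU_1$ large it is therefore fixed by $\sU$. \findem

\begin{proposition}
Let $f$ be supercuspidal at $v$.
\begin{enumerate}
\item[(a)] The operator $f$ has finite rank on every $B_r$.
\item[(b)] Suppose also that $f$ is supported in $\prod_x\calG(\calO_x)$.
For any system of legs and $t$ sufficiently regular, $fH(t)\to fB_r$ is
bijective.
\end{enumerate}
\end{proposition}

\dem (a) Take generic legs, and $C$ large. Let $h\in fB_r$ lie in $H(t)$,
with $t$ a $C$-regular point. At infinite level at $v$, the image of $h$
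in the $\sU$-coinvariants vanishes. The same holds for its restriction to
the $\sQ$-part of the horosphere $Y_j^t$. By Lemma 1 this restriction is
fixed by $\sU$, so it is zero. By 2.2, $h$ maps to zero in $H_j(t)$, and
so $h\in H(t-\epsilon_j)$. Lemma 2 of 1.3, with $J=\emptyset$, puts $h$ in
one of finitely many spaces $H(t^0)$.

(b) The functions on $\calG(\calO_v)/K_v$ which are supercuspidal form a
two-sided ideal. Let $\varepsilon$ be its unit. It is killed by averaging
over $\sU\cap\calG(\calO_v)$, so Lemma 1 gives $\varepsilon H_j(t)=0$. By
(\ref{les}), $\varepsilon H(t)\to\varepsilon B_r$ is bijective. \findem

\section{The action of the cyclic group}

\subsection{Situations A and B}

Let $r\ge1$. The generator $\tau$ of $\ZZ/r$ acts on the stack and on
$\calF$ by relabelling the legs. By (A), the group
$\Pi_{I_r}\rtimes\langle\tau\rangle$ acts on $B_r$. The {\em norm} of
$\tilde g\in\Pi_{I_r}\subset(\Pi_I)^r$ is the first component of
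$(\tilde g\tau)^r$, that is, the product of the components of $\tilde g$
in cyclic order. The norms are the $g\in\Pi_I$ whose degree is divisible
by $r$, and $g$ determines $\tilde g\tau$ up to conjugacy. For $f$ of
finite rank on $B_r$, we put
$$\Theta_r(f,g)=\Tr(f\tilde g\tau,B_r).$$
This is the trace in Ng\^o's situation B. By the lemma of Saito and
Shintani \cite[3.3]{N}, the trace in his situation A is $\Theta_1(f,g)$.

If $f$ has finite rank on $B_0$, its image is cuspidal by (C). For all
$g\in\Pi_I$ we put
$$\Theta_0(f,g)=\Tr\Bigl(\prod_iS_{V_i,g_i}\circ f,\ B_0\Bigr)
=\sum_\psi\Tr(f,\mathfrak H_\psi)\prod_{i\in I}\Tr(\psi(g_i),V_i).$$
Each $\Theta_r(f,\cdot)$ is a continuous class function.

\subsection{The period and the main theorem}

A subgroup $\Gamma'\subset W\rtimes\Gamma$ is {\em elliptic} if it maps
onto $\Gamma$ and fixes no non-zero vector of the root lattice. The group
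of coinvariants $\Lambda_{\Gamma'}$ maps onto $\pi_1(G)_\Gamma$.

\begin{definition}
Let $e(G)$ be the least positive integer which kills the torsion of
$\Lambda_{\Gamma'}$ for every elliptic $\Gamma'$. For $r,r'\ge0$, write
$r\sim r'$ if the following holds for every elliptic $\Gamma'$ and every
torsion element $\nu\in\Lambda_{\Gamma'}$: either $r\nu=r'\nu$, or both
$r\nu$ and $r'\nu$ have non-zero image in $\pi_1(G)_\Gamma$.
\end{definition}

Congruence modulo $e(G)$ implies $r\sim r'$. The two conditions are
equivalent if $r'=0$, or if $\pi_1(G)_\Gamma$ is torsion-free. For an
inner form of $\GL_d$, an elliptic $\Gamma'$ is a transitive permutation
group, so $\Lambda_{\Gamma'}=\ZZ$ and $e(G)=1$. One finds $e=d$ for
${\rm SL}_d$ and $e=2$ for ${\rm Sp}_{2d}$. For $G_2$, $F_4$ and $E_8$,
the period is the least common multiple of the coefficients of the highest
root, namely $6$, $12$ and $60$. For ${\rm PGL}_d$, $r\sim r'$ means
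$\gcd(r,d)=\gcd(r',d)$.

\begin{theorem}
Let $G$ be any connected reductive group over $F$. Let $r,r'\ge0$ satisfy
$r\sim r'$, for instance $r\equiv r'$ modulo $e(G)$. Let $f$ be a Hecke
operator of finite rank on $B_r$ and on $B_{r'}$. Then
$$\Theta_r(f,g)=\Theta_{r'}(f,g)$$
for every $g\in\Pi_I$ for which both sides are defined.
\end{theorem}

The case $r'=1$ is $(*)$. For an inner form of $\GL_d$, the case
$(r,r')=(1,0)$ computes the virtual module $B_1$. For any division algebra
it gives the expression conjectured in \cite[2.2]{N}, for which compare
\cite{La1}.

\begin{theorem}
Suppose that $G$ is split and that the character group of its centre has
cyclic torsion. If $r\not\sim r'$, there are a level, a representation $V$
of degree zero, an operator $f$ supercuspidal at one place and an element
$g$ such that $\Theta_r(f,g)\ne\Theta_{r'}(f,g)$.
\end{theorem}

\subsection{The heuristic argument}

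This paragraph is not used in the proofs. The conjectures of Arthur and
Kottwitz suggest that the discrete part of $B_r$ is a sum of spaces
$(\mathfrak A_\psi\otimes V^{\otimes r})^{S_\psi}$. Here $S_\psi$ is the
centralizer of a discrete parameter, and $\mathfrak A_\psi$ does not
depend on $r$. The contribution of $\psi$ to $\Theta_r(f,g)$ would be the
average over $s\in S_\psi$ of
$$\Tr(fs,\mathfrak A_\psi)\,\Tr(s^r\psi(g),V).$$
The elements $s$ define elliptic endoscopic data, and $e(G)$ is a common
multiple of their orders. So endoscopy is what makes $(*)$ fail for some
$r$.

\section{Counting}

\subsection{A lifting lemma}

Let $\bar Y$ be a proper scheme over $k$, let $U\subset U'$ be open
subsets, and let $\calF$ be a constructible complex on $U'$. For an open
$O\subset U'$, let $\calF_O$ be the extension by zero of $\calF|_O$ to
$\bar Y$. For a closed $C\subset\bar Y\times\bar Y$ with projections
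$c_1,c_2$, put $C_*=Rc_{2*}c_1^*$.

Let $D_j$ and $Z_j$, for $j\in\Delta$, be closed subsets of $\bar Y$ with
$U=U'-\bigcup Z_j$. For $J\subset\Delta$ put
$$U_J=U-\bigcup_{j\notin J}D_j,\qquad U'_J=U'-\bigcup_{j\notin J}Z_j,
\qquad E_J=U_J\cap\bigcap_{j\in J}D_j.$$
The $E_J$ partition $U$. Suppose that $c_2(c_1^{-1}(U_J))\subset U'_J$ for
all $J$. A morphism $\Phi:C_*\calF_U\to\calF_{U'}$ then induces morphisms
$C_*\calF_{U_J}\to\calF_{U'_J}$.

\begin{lemma}
Assume that for every $J$
\begin{enumerate}
\item[(i)] the restriction $H_c^*(U_J)\to H_c^*(E_J)$ is surjective;
\item[(ii)] the composite
$H_c^*(U_J)\xrightarrow{\Phi}H_c^*(U'_J)\to H_c^*(U'_J-U)$ is zero.
\end{enumerate}
Put $C'=C\cup\bigcup_j(D_j\times Z_j)$. Then the composite
$\Phi':C'_*\calF_U\to C_*\calF_U\to\calF_{U'}$ factors through $\calF_U$.
\end{lemma}

\dem Write $D_J=\bigcup_{j\in J}D_j$, $Z_J=\bigcup_{j\in J}Z_j$ and
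$Z=Z_\Delta$. We must show that $\Phi'|_Z=0$.

By (i), choose graded subspaces $M_J\subset H_c^*(U_J)$ which map
isomorphically to $H^*_c(E_J)$. For every $J'$, the map
\begin{equation}\label{split}
\bigoplus_{J\cap J'\ne\emptyset}M_J\longrightarrow H_c^*(U\cap D_{J'})
\end{equation}
is bijective. To see this, filter $U\cap D_{J'}$ by the open unions of its
strata $E_J$ with $|J|\le m$, and use induction on $m$.

Let $z\in Z$ and $J'=\{j:z\in Z_j\}$. The fibre of $C'$ over $z$ meets $U$
exactly in $U\cap D_{J'}$. For an open $O\subset U$, the stalk of
$C'_*\calF_O$ at $z$ is therefore $R\Gamma_c(O\cap D_{J'})$. In particular
$(C'_*\calF_{U_J})|_Z$ is supported on $Z_J$. Pull-back of classes gives a
morphism from the constant complex $M_J$ to $C'_*\calF_{U_J}$. Its
restriction to $Z$ thus factors through the constant complex
$(M_J)_{Z_J}$. We obtain a morphism
$$\bigoplus_{J\ne\emptyset}(M_J)_{Z_J}\longrightarrow(C'_*\calF_U)|_Z,$$
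which is an isomorphism because its stalks are the maps (\ref{split}).

On the summand of index $J$, the morphism $\Phi'|_Z$ factors through a
morphism $(M_J)_{Z_J}\to\calF_{U'_J}|_Z$. The target is supported on
$Z_J$. So this morphism is the same thing as a graded linear map
$M_J\to H_c^*(U'_J-U)$. By construction it is the map in (ii), which is
zero. \findem

\subsection{The fixed point formula}

We recall Varshavsky's theorem \cite[Theorem 1.2.2]{V2}. Let $\bar Y$, $C$,
$U$ and $\calF$ be defined over $\FF_{q^s}$, with $\bar Y$ proper and
$c_2$ quasi-finite over $U$. Suppose that $\bar Y-U$ is {\em locally
invariant}: each of its points has a neighbourhood $O$ such that $C$ does
not meet $(O\cap U)\times(O-U)$. Suppose also that $q^s$ exceeds the
nilpotence orders of the nilradicals of $c_2^{-1}(\bar Y-U)$ and of the
geometric fibres of $c_2$ over $U$. Then, for every morphism
$\Phi:C_*\calF_U\to\calF_U$ over $k$, the trace of $\Phi\circ\Frob$ on
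$H_c^*(U)$ is the sum of its traces on the stalks at the fixed points in
$U$, which are finite in number.

Let $r\ge1$. Let $S$ be the quotient by $\langle\tau\rangle$ of the space
of pairwise distinct legs. The stack, the complex $\calF$, the truncations
and the Hecke correspondences all descend to $S$.

\begin{theorem}
Let $f$ have finite rank on $B_r$, and let $t$ be sufficiently regular.
There are a dense open $S^\circ\subset S$ and an integer $s_0$ with the
following property. For $s\ge s_0$ and $z\in S^\circ(\FF_{q^s})$, the
trace of $f\circ\Frob_z$ on $B_r$ is the sum of its traces on the stalks
of $\calF$ at the fixed points in $Y_z^{\le t}$, each divided by the
number of automorphisms of the point.
\end{theorem}

\dem Choose an integer $\kappa\ge1$ such that the correspondence defining
$f$ changes the degree of every stable parabolic by at most $\kappa$. We
pass to coarse moduli spaces, replace $\calF$ by its direct image, and
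replace the correspondence by its image in the product. This changes
neither the cohomology nor the weighted sum. During the proof we shrink
$S$ finitely many times.

Over $S$, put $U=Y^{\le t}$ and $U'=Y^{\le t+\kappa\sum\epsilon_j}$. By
Corollary 2 of 1.4, we may assume that the disjoint subsets
$\{t_j-\kappa<d_j\le t_j\}$ and $\{d_j>t_j\}$ of $U'$ are closed. Take any
compactification $\bar Y$ of $U'$ over $S$, and blow it up outside $U'$ so
that their closures $D_j$ and $Z_j$ are disjoint. Let $C$ be the closure
of the correspondence in $\bar Y\times_S\bar Y$. Both projections of the
Hecke correspondence are finite, and points of $U$ correspond only to
points of $U'$. So the closure adds no point above $U$ on either side. We
have
$$U_J=Y^{\le t-\kappa\sum_{j\notin J}\epsilon_j},\qquad
U'_J=Y^{\le t+\kappa\sum_{j\in J}\epsilon_j},$$
and hence $c_2(c_1^{-1}(U_J))\subset U'_J$.

We check the hypotheses of 4.1 on the geometric generic fibre. By 2.2, the
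spaces $H^*_c(U_J)$, $H^*_c(U)$ and $H^*_c(U'_J)$ are subspaces of $B_r$.
Since $f$ has finite rank, $fB_r\subset H_c^*(U)$ for $t$ sufficiently
regular. This gives (ii). The stratum $E_J$ is a disjoint union of open
and closed pieces, indexed by the $t'$ with $t_j-\kappa<t'_j\le t_j$ for
$j\in J$ and $t'_j=t_j-\kappa$ for $j\notin J$. The piece of index $t'$
has cohomology $H_J(t')$. By 2.2, the space $H(t')$ maps onto it, and it
maps to zero on the pieces whose index is not $\le t'$. This gives (i).

These are statements about morphisms of constructible sheaves on $S$, so
we may assume them on all geometric fibres. By (A), we may also assume
that on every fibre $H_c^*(U)$ is a subspace of $B_r$ containing $fB_r$.

On the fibre at $z$, Lemma 1 of 4.1 provides
$\tilde\Phi:C'_*\calF_U\to\calF_U$. It induces the restriction of $f$ to
$H_c^*(U)$, so that $\tilde\Phi\circ\Frob_z$ has the required trace. Above
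$U$, for the second projection, it is the original correspondence. If
$(a,b)\in C'$ with $a\in U$ and $b\notin U$, then $(a,b)$ lies in some
$D_j\times Z_j$. Since $D_j\cap Z_j=\emptyset$, the complement of $U$ is
locally invariant under $C'$. Finally $C'$ is of finite type over $S$, so
the nilpotence orders are bounded independently of $z$. Varshavsky's
theorem therefore applies for all large $s$. \findem

\subsection{Fixed points above the cyclic points}

Call $u\in X'(\FF_{q^n})^I$ {\em admissible} if the $u_i$ lie over
pairwise distinct places $x_i$ of degree $n$. If $n=rs$, the legs
$(\sigma^{as}u_i)_{i,a}$ define a point $z_r(u)\in S(\FF_{q^s})$. This is
a cyclic point in the sense of \cite[5.2]{N}. With the appropriate
orientation of $\tau$, its Frobenius is of the form $\tilde g\tau$, and
$\tilde g$ has norm $\Frob_u$. So the trace of $f\circ\Frob_{z_r(u)}$ on
$B_r$ is $\Theta_r(f,\Frob_u)$.

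For $\gamma\in G(L)$, let $\gamma_u\in G(\bA)$ be equal to $\gamma$ at the
points $u_i$ and to $1$ elsewhere. For any $r\ge0$, let $\frakC_r(u)$ be
the groupoid of triples
$(b,\gamma,\xi)\in G(L)\times G(L)\times G(\bA)/K\Xi$ such that
$$b\,\sigma(\gamma)\,b^{-1}=\gamma,\qquad b\,\sigma(\xi)=\gamma_u^r\,\xi,$$
the second equation being an equation in $G(\bA)$. The morphisms are given
by the action
$h(b,\gamma,\xi)=(hb\sigma(h)^{-1},h\gamma h^{-1},h\xi)$ of $G(L)$. The
element $\xi^{-1}\gamma\xi$ lies in $G(\bA)$. The {\em weight} of the
triple is
$$\sum_{\zeta\in\Xi}\Bigl(f*\prod_ih_{V_i,x_i}\Bigr)(\zeta\,\xi^{-1}\gamma\xi).$$
Let $\#\frakC_r(u)$ be the sum over isomorphism classes of the weights,
divided by the numbers of automorphisms, whenever this sum is finite.

\begin{proposition}
For $r\ge1$, the fixed points of $f\circ\Frob_{z_r(u)}$, weighted by the
traces on the stalks, are described by $\frakC_r(u)$ with its weights. If
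$f$ has finite rank on $B_0$ and the sum is finite, then
$\Theta_0(f,\Frob_u)=\#\frakC_0(u)$.
\end{proposition}

\dem Every $G$-torsor over $L$ is trivial. So a shtuka over $k$ is given
by $\phi=b\sigma$ and by a coset $\xi$ in $G(\bA)$ which is fixed by
$\phi$ outside the legs. Frobenius acts by $\xi\mapsto\phi^s\xi$. A fixed
point is an element $\gamma\in G(L)$ commuting with $\phi$, such that
$\gamma\xi$ and $\phi^s\xi$ are related by the Hecke correspondence.

Outside the $x_i$, Lang's theorem gives a representative of $\xi$ fixed by
$\phi$, unique up to $K\Xi$. The relative position of $\phi^s\xi$ and
$\gamma\xi$ is then $\xi^{-1}\gamma\xi$.

At $x_i$, let $\xi_m$ be the coset at $\sigma^mu_i$, for $m\in\ZZ/n$. The
conditions are $\xi_m=\phi\xi_{m-1}$ for $s\nmid m$, and
$\gamma\xi_{m+s}=\phi^s\xi_m$. They express all the $\xi_m$ in terms of
$\xi_0$, and leave the single condition $\phi^n\xi_0=\gamma^r\xi_0$. By
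Lang's theorem this holds for a representative $\xi_0$, unique up to
$K_{x_i}$. The family $(\phi^m\xi_0)_{0\le m<n}$ is then the general
solution of $\phi\xi=\gamma_u^r\xi$ at $x_i$. The modification of the
shtuka at $u_i$ is $\xi_0^{-1}\gamma\xi_0$. Frobenius permutes cyclically
the $r$ Satake factors above $x_i$, which live in even degrees. Its trace
on their product is thus $h_{V_i,x_i}(\xi_0^{-1}\gamma\xi_0)$.

For $r=0$, the number $\#\frakC_0(u)$ is the sum of the diagonal entries
of $f*\prod h_{V_i,x_i}$ acting on $B_0$. We conclude by (B). \findem

\subsection{The elliptic terms}

The sum of the local homomorphisms of Kottwitz \cite[\S7]{Ko} is a
homomorphism $\deg:G(\bA)\to\pi_1(G)_\Gamma$. It is functorial, invariant
under $\sigma$, and trivial on $G(L)$. For a torus $T$ it takes its values
in the Galois coinvariants $X_*(T)_{\Gal}$. The next lemma is a form of
Tate--Nakayama duality.

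\begin{lemma}
An element of $T(\bA)$ has degree zero if and only if it can be written
$b'\sigma(c)c^{-1}$, with $b'\in T(L)$ and $c\in T(\bA)$.
\end{lemma}

\dem We show that $\deg:T(\bA)/T(L)(\sigma-1)T(\bA)\to X_*(T)_{\Gal}$ is
bijective. Tori have trivial $H^1$ over $L$ and over its completions, so
both sides are right exact in $X_*(T)$. We may thus assume that $T$ is
induced, and then by Shapiro's lemma that $T=\mathbb G_m$. In that case
$\sigma-1$ is surjective on the integral id\`eles and on the Jacobian, by
Lang's theorem. \findem

Suppose that $\gamma$ is strongly regular in a triple $(b,\gamma,\xi)$,
that is, its centralizer is a maximal torus. Its image $a$ in the adjoint
quotient of $G$ is an $F$-point. The centralizers of the elements above
$a$ are canonically identified with one $F$-torus $T_a$, and under this
identification $b\sigma$ acts as $\sigma$. Put
$\nu(a)=\deg(\gamma_u)\in X_*(T_a)_{\Gal}$. The Galois group acts on
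$X_*(T_a)\simeq\Lambda$ through a subgroup $\Gamma'$ of $W\rtimes\Gamma$.
We call $a$ and the triple {\em elliptic} if $\Gamma'$ is elliptic.

\begin{proposition}
\begin{enumerate}
\item[(a)] For $t$ sufficiently regular, independently of $u$, every
elliptic fixed point of non-zero weight lies in $Y^{\le t}$.
\item[(b)] If $r\sim r'$ and $a$ is elliptic, the triples above $a$
contribute equally to $\#\frakC_r(u)$ and to $\#\frakC_{r'}(u)$.
\end{enumerate}
\end{proposition}

\dem (a) Let $\kappa$ be as in 4.2. The semilinear map
$\gamma^{-1}\phi^s$ permutes the stable parabolics and changes their
degrees by at most $\kappa$. Apply Lemma 1 of 1.2 with $J=\emptyset$. If
$\alpha_j(\mu)>2c_0+\kappa$, this map fixes $\sB_j$, so $\gamma\in\sB_j$.
Then $T_a\subset\sB_j$, and $2\rho_j$ is a non-zero rational character of
$T_a$ in the root lattice. This contradicts ellipticity. Hence $\mu$ is
bounded, and so are the $d_j$.

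(b) We may assume that some triple above $a$ has non-zero weight. As
$(V_i)$ has degree zero, $\nu(a)$ then pairs to zero with the rational
characters of $G$. By ellipticity it is a torsion element. The equation
$b\sigma(\xi)=\gamma_u^r\xi$ forces $r\nu(a)$ to vanish in
$\pi_1(G)_\Gamma$, and the same holds for $r'$. Since one of the two
groupoids has an object above $a$, the relation $r\sim r'$ gives
$r\nu(a)=r'\nu(a)$. By Lemma 1, write
$\gamma_u^{r'-r}=b'\sigma(c)c^{-1}$ in $T_a(\bA)$. Then
$$(b,\gamma,\xi)\longmapsto(b'b,\gamma,c\,\xi)$$
is an equivalence between the parts of $\frakC_r(u)$ and $\frakC_{r'}(u)$
above $a$. It preserves $\xi^{-1}\gamma\xi$, and hence the weights.
\findem

\section{The base change identity}

In 5.1--5.3 we prove Theorem 2 of 3.2. We fix $r\sim r'$, and $f$ of
finite rank on $B_r$ and $B_{r'}$.

\subsection{Chebotarev's theorem and generic functions}

For each subgroup of $W\rtimes\Gamma$ which fixes a non-zero vector of the
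root lattice, choose one such vector. Let $\mathcal X$ be the finite set
of their $W\rtimes\Gamma$-conjugates. There is a constant $c_1$, depending
only on $f$, with the following property. Suppose that $\gamma$ is
strongly regular and that, at the places of $N$, it is geometrically
conjugate modulo the centre to an element of the support of $f$. Then
$|\sum_{v\in N}\deg(v)\,v(\chi(\gamma))|\le c_1$ for every rational
character $\chi\in\mathcal X$ of its centralizer.

Call $\lambda\in\Lambda$ {\em generic} if it is regular dominant and
$|\langle\chi,\lambda\rangle|>c_1$ for all $\chi\in\mathcal X$. Let
$y\in X'$ be a place at which $G$ splits. Let $\pi_y$ be a uniformizer and
$\Iw\subset K_y$ the standard Iwahori subgroup. Let $B_r^+$ be the space
of $\Iw$-invariants in the cohomology of level $N+y$.

\begin{proposition}
Let $f_y$ be a linear combination of characteristic functions of double
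cosets $\Iw\,\pi_y^\lambda\,\Iw$ with $\lambda$ generic. If $f'=f*f_y$ has
finite rank on $B_r^+$ and $B_{r'}^+$, then
$\Theta_r(f',g)=\Theta_{r'}(f',g)$.
\end{proposition}

\dem Let $u$ be admissible of large degree $n$, and consider a triple of
non-zero weight for $f'$. By the Iwahori factorization and successive
approximation, an element of $\Iw\,\pi_y^\lambda\,\Iw$ is conjugate to an
element of valuation $\lambda$ in the split torus. So $\gamma$ is strongly
regular. If it were not elliptic, $T_a$ would have a rational character
$\chi\in\mathcal X$. The function $\chi(\gamma)\in F^\times$ is a unit
outside $N$, $y$ and the $x_i$, and the $x_i$ have degree $n$. The product
formula gives
$$\deg(y)\langle\chi',\lambda\rangle+m\equiv0\pmod n,\qquad
\chi'\in\mathcal X,\quad|m|\le c_1.$$
The left side is non-zero and bounded independently of $n$. This is absurd
for large $n$, so all the triples of non-zero weight are elliptic.

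Now 4.2, 4.3 and Proposition 2(a) of 4.4 give
$\Theta_r(f',\Frob_u)=\#\frakC_r(u)$, provided that $z_r(u)\in S^\circ$.
For $r=0$ there is no such condition, and the sum is finite by the
argument of Proposition 2(a) of 4.4, applied to $\gamma$. The same holds
for $r'$. By Proposition 2(b) of 4.4, the identity holds at $\Frob_u$.

It remains to see that these elements are dense, up to conjugacy, among
the $g$ for which both sides are defined. Take an open neighbourhood of
such a $g$. By Chebotarev's theorem there are arbitrarily large $n$,
divisible by the non-zero ones among $r$ and $r'$, for which
$\gg q^{n|I|}$ points $u\in X'(\FF_{q^n})^I$ have a Frobenius conjugate
into this neighbourhood. Only $o(q^{n|I|})$ points fail to be admissible.
The same bound holds for the points with $z_r(u)\notin S^\circ$, because
$z_r$ has fibres of size at most $r$ and $S-S^\circ$ has dimension less
than $r|I|$. We conclude by continuity. \findem

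\subsection{The auxiliary place}

\begin{lemma}
There is a place $y\in X'$ at which $G$ splits, such that all the Satake
parameters at $y$ occurring in $fB_r\oplus fB_{r'}$ have connected
centralizer in $\hat G$.
\end{lemma}

\dem This space is finite-dimensional and stable under the excursion
operators. By (B), its Satake parameters come from finitely many $\psi$.
Compose these with a faithful representation of ${}^LG$. Each irreducible
constituent is a twist of a representation of $\pi_1(X')$ by a character
$c^{\deg}$ \cite[1.3]{De}. Take $y$ totally split in a sufficiently large
finite extension of $F$. Then all the eigenvalues of the $\psi(\Frob_y)$
lie in the group $\ell^\ZZ(1+\ell^2\overline\ZZ_\ell)$, which is
torsion-free. So each Satake parameter generates a Zariski dense subgroup
of a torus, and the centralizer of a torus is connected. \findem

Fix such a $y$. Let $\calH$ be the Iwahori--Hecke algebra at $y$ and
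$\varepsilon\in\calH$ the idempotent of $K_y$. Let $\calA=\Ql[\Lambda]$ be
Bernstein's subalgebra, with basis $(\theta_\lambda)$. It is the ring of
functions on the dual torus $\hat T$, and $\calA^W$ is the centre of
$\calH$. For dominant $\lambda$, the element $\theta_\lambda$ is a
multiple of the characteristic function of $\Iw\,\pi_y^\lambda\,\Iw$. The
next lemma is a form of Kato's criterion \cite{Ka}.

\begin{lemma}
A $W$-orbit in $\hat T$ whose elements have connected centralizers
contains a point $\eta$ for which there is
$p\in\calA\cap\calH\varepsilon\calH$ with $p(\eta)\ne0$.
\end{lemma}

\dem Put $\delta=\prod(1-\theta_{-\beta})$ and
$c=\prod(1-q_y^{-1}\theta_{-\beta})$, the products being over the positive
coroots. Choose $\eta$ with $|\eta|$ dominant, so that $c(\eta)\ne0$. Put
$\partial(a)=\sum_{w\in W}w(a/\delta)$. The algebra $\calH$ acts
faithfully on $\calH\varepsilon\simeq\calA$. By Macdonald's formula,
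$\varepsilon$ acts as a non-zero multiple of $a\mapsto\partial(ca)$.

By connectedness, the stabilizer of $\eta$ in $W$ is generated by the
reflections in the $\beta$ with $\theta_\beta(\eta)=1$. Near the orbit of
$\eta$, the algebra $\calA$ is therefore free over $\calA^W$, with
different generated by $\delta$. So the pairing $\partial(aa')$ is perfect
there. Hence there are $a_m,a'_m\in\calA$ and $z\in\calA^W$, with
$z(\eta)\ne0$, such that $\sum_ma_m\partial(a'_ma)=za$ for all $a$. Then
$p=\sum_ma_m\varepsilon a'_m$ is a non-zero multiple of $zc$. \findem

\subsection{End of the proof}

Lift $g$ to the fundamental group of $X'-y$. Put
$M_r=\calH\cdot fB_r\subset B_r^+$. This space is finite-dimensional,
because $\calH$ is finite over its centre. Let $\Psi$ be the operator
$f\tilde g\tau$ on $M_r$, or $f\prod S_{V_i,g_i}$ if $r=0$. It commutes
with $\calH$. Choose a composition series of the graded $\calH[\Psi]$-module
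$M_r$. Each factor is a simple $\calH$-module on which $\Psi$ is a scalar.
For a simple module $E$, let $m_r(E)$ be the sum of these scalars, with
their cohomological signs, over the factors isomorphic to $E$. Since
$\varepsilon M_r=fB_r$, we have
$$\Theta_r(f,g)=\sum_{E\ {\rm spherical}}m_r(E).$$
It suffices to show that $m_r(E_0)=m_{r'}(E_0)$ for each spherical $E_0$
occurring in $M_r\oplus M_{r'}$.

Apply Lemma 2 of 5.2 to the Satake parameter of $E_0$, and let $\eta$ and
$p$ be the result. The element $p$ kills all the non-spherical simple
modules. A simple quotient of $\calH\otimes_\calA\eta$ has the weight
$\eta$, so it is not killed by $p$. It is therefore spherical, and equal
to $E_0$. Thus $\eta$ is a weight of $E_0$, and of no other simple module.

For every $\lambda$, the operator $f*p\theta_\lambda$ maps $B_r^+$ into
$M_r$. So it has finite rank, and
$$\Theta_r(f*p\theta_\lambda,g)=\sum_Em_r(E)\,\Tr(p\theta_\lambda,E).$$
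The same holds for $r'$. By 5.1, the two expressions agree whenever all
the exponents occurring in $p\theta_\lambda$ are generic. This is the case
for all $\lambda$ in a translate of an open cone, and distinct characters
of $\Lambda$ are linearly independent on such a set. The coefficient of
the character $\lambda\mapsto\theta_\lambda(\eta)$ is $m_r(E_0)p(\eta)$
times the multiplicity of $\eta$ in $E_0$. Hence $m_r(E_0)=m_{r'}(E_0)$,
and Theorem 2 of 3.2 is proved. \findem

\subsection{The converse}

We prove Theorem 3 of 3.2, using the constant model of $G$ and a set $I$
with one element. After exchanging $r$ and $r'$ if necessary, there are an
elliptic $\Gamma'\subset W$ and an element $\nu\in\Lambda$ in the rational
span of the coroots, such that $r\nu$ vanishes in $\pi_1(G)$ and
$(r-r')\nu\ne0$ in $\Lambda_{\Gamma'}$.

\medskip
\noindent{\em Step 1: reduction to a cyclic group.}
Choose $s\in\hat T^{\Gamma'}$ with $\nu(s)^{r-r'}\ne1$. Its stabilizer in
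$W$ is elliptic. It has the form $W_s^\circ\rtimes A$, where $W_s^\circ$
is the Weyl group of the connected centralizer and $A$ preserves its
simple roots. The group $A$ embeds in the fundamental group of
$\hat G_{\rm der}$, which is the torsion of the character group of the
centre of $G$. So $A$ is cyclic. Let $w$ be a twisted Coxeter element in
the coset of a generator. It fixes no non-zero vector in the span of the
roots of $W_s^\circ$ \cite[\S7]{Sp}, and it acts as the generator on the
orthogonal complement. Thus $w$ is elliptic, and we may take
$\Gamma'=\langle w\rangle$. After adding an element of $(1-w)\Lambda$, we
may also assume that $\nu$ is regular.

\medskip
\noindent{\em Step 2: an object of $\frakC_r(u)$.}
Let $T\subset G$ be the maximal torus of type $w$ over $\FF_q$, and $m$
the order of $w$. Choose a place $z$ of degree prime to $m$, and an
element $b_z\in T(\bA)$ supported above $z$, of degree $-r\nu$. In $G$ it
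has trivial Newton point and trivial Kottwitz invariant. So there is
$\xi_z\in G(\bA)$, supported above $z$, with $b_z\sigma(\xi_z)=\xi_z$
\cite{Ko}. Let $K_T\subset\prod T(\calO_x)$ be an open subgroup such that
$\xi_z^{-1}K_T\xi_z$ is integral.

Composing $\nu$ with the norm gives a homomorphism from the id\`ele class
group of $F\FF_{q^m}$ to $T(F)\backslash T(\bbA)/K_T$. Its image is
finite, because $\nu$ pairs to zero with the rational characters of $T$.
By class field theory and Chebotarev's theorem, there are a place $x\ne z$,
a point $u$ above it and an element $\gamma\in T(F)$ such that $\gamma$
has valuation $\nu$ at $u$ and lies in $K_T$ outside $x$. We may take
$\deg x$ divisible by $m$ and by the non-zero ones among $r$ and $r'$. The
element $\gamma$ is strongly regular and elliptic.

By Lemma 1 of 4.4, $\gamma_u^rb_z=b\sigma(c)c^{-1}$ with $b\in T(L)$ and
$c\in T(\bA)$. Put $\xi=c\,\xi_z$. Then $(b,\gamma,\xi)$ is an object of
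$\frakC_r(u)$. The element $\gamma'=\xi^{-1}\gamma\xi$ is integral outside
$x$ and equal to $\gamma$ outside $z$.

\medskip
\noindent{\em Step 3: the Hecke operator.}
Let $V$ have extremal weight $\nu$. Choose a place $v$ of large degree
prime to $m$, so that the reduction $\bar\gamma$ at $v$ is strongly
regular. Let $\vartheta$ be a character of the finite torus at $v$, and
$W_w$ the centralizer of $w$. The Deligne--Lusztig character
$R_T^\vartheta$ takes the value $\sum_{w'\in W_w}\vartheta(w'\bar\gamma)$
at $\bar\gamma$ \cite{DL}. The mean square of this value is $|W_w|$, so it
is non-zero for a proportion at least $1/|W_w|$ of the $\vartheta$. As
$\deg v$ is large, one of these $\vartheta$ is in general position. Then
$R_T^\vartheta$ is cuspidal. Let $f_v$ be its inflation to $G(\calO_v)$,
extended by zero. This function is supercuspidal.

Let $N$ be supported on $v$, $z$ and the places other than $x$ where the
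reduction of $\gamma$ is not strongly regular. At the places of $N$ other
than $v$, let $f$ be the characteristic function of a small integral
neighbourhood of $\gamma'$. Only finitely many $F$-points of the adjoint
quotient can carry a triple of non-zero weight. We shrink the
neighbourhoods so that only the image of $\gamma$ remains, and so that
their elements with this image are rationally conjugate to $\gamma'$.

If $(b_1,\gamma_1,\xi_1)$ is any triple of non-zero weight, then
$\xi_1^{-1}\gamma_1\xi_1$ is conjugate to $\gamma'$ in $G(\bbA)$. At the
places of $N$ other than $v$ we have just arranged this. At $x$ it holds
because $T$ splits there. At the other places both elements are integral
with strongly regular reduction, and we apply Lang's theorem and Hensel's
lemma to the transporter.

\medskip
\noindent{\em Step 4: the two traces.}
The operator $f$ acts through a finite group of automorphisms of the
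truncations. By Proposition 2 of 2.3, Grothendieck's trace formula, 4.3
and Proposition 2(a) of 4.4, we have $\Theta_r(f,\Frob_u)=\#\frakC_r(u)$,
and likewise for $r'$. The function $h_{V,x}$ is non-negative. So all the
weights are non-negative multiples of $R_T^\vartheta(\bar\gamma)$, and the
weight of $(b,\gamma,\xi)$ is not zero. Hence $\Theta_r(f,\Frob_u)\ne0$.

Suppose that $(b_1,\gamma_1,\xi_1)\in\frakC_{r'}(u)$ has non-zero weight.
Since $H^1(L,T)=0$, we may assume that $\gamma_1=\gamma$, and then
$b_1\in T(L)$. By Step 3, $\xi_1\in c_1\xi\,G(\bbA)$ for some
$c_1\in T(\bA)$. Comparing the equations satisfied by $\xi$ and $\xi_1$,
we get
$$\gamma_u^{r'-r}=b_1b^{-1}\sigma(c_1)c_1^{-1}.$$
Taking degrees gives $(r'-r)\nu=0$ in $\Lambda_{\Gamma'}$, a
contradiction. Hence $\Theta_{r'}(f,\Frob_u)=0$. \findem

\end{document}
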